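\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\se}{\mathcal E}
\newcommand{\sa}{\mathcal A}
\newcommand{\sbb}{\mathcal B}
\newcommand{\sll}{\mathcal L}
\newcommand{\su}{\mathcal U}
\newcommand{\sg}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title[Regularization by noise on rough domains]{Regularization by Noise for the Euler Equations on Planar Domains with Rough Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove that a H\"older continuous transport noise which vanishes at the wall makes the two-dimensional Euler equations well posed for square integrable vorticity on every bounded, finitely connected domain without punctures. No regularity of the boundary is assumed, and the noise may be arbitrarily weak. The solution is global, pathwise unique and a Lipschitz function of its data in the norm of the vorticity. As an application we show that without forcing the vorticity converges almost surely to a constant.

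\section{Introduction}

We study the vorticity $\omega$ of an ideal fluid in a bounded domain $\Omega\subset\R^2$, subject to
\begin{equation}\label{euler}
d\omega+u\cdot\nabla\omega\,dt+\sum_k\sigma_k\cdot\nabla\omega\circ dW^k=f\,dt .
\end{equation}
Here $u$ is the divergence-free field which is tangent to $\partial\Omega$, has curl $\omega$ and has given circulations around the holes of $\Omega$. The $\sigma_k$ are divergence free and the $W^k$ are independent Brownian motions. Without noise there are two obstacles to uniqueness: the vorticity may be unbounded, and the boundary may be singular. In the plane the rough, translation invariant noise of Kraichnan is known to remove the first obstacle. It has remained open whether noise can do this in the presence of a wall, where the noise must degenerate, and whether it can also remove the second. We show that it does both.

Our noise is Kraichnan's velocity field of exponent $\alpha$, conditioned to vanish outside $\Omega$. It is determined by $\Omega$, $\alpha$ and an arbitrary positive intensity. We assume only that the complement of $\Omega$ has finitely many components, none of which is a point, and that $0<\alpha<1/4$. If $\Omega$ satisfies a uniform exterior disc condition, for example if it is convex or $C^{1,1}$, then every $\alpha<1/2$ is allowed. We prove that for $\omega_0\in L^2(\Omega)$ and $f\in L^1_tL^2_x$ equation \eqref{euler} has exactly one solution with no flux of vorticity through the wall. This solution has $s$ derivatives in the interior for every $s<1-\alpha$, and two solutions with the same force and circulations satisfy
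\begin{equation}\label{introlip}
\E\sup_{t\le T}\|\omega(t)-\omega'(t)\|_{L^2}^2\le C\|\omega_0-\omega_0'\|_{L^2}^2 ,
\end{equation}
with $C$ uniform on bounded sets of data. On a general domain the uniqueness is new even for bounded vorticity. We do not treat vorticity in $L^p$ for $p<2$, and we do not know whether the bound $1/4$ is necessary.

Two examples explain the mechanism and the exponents. In the plane, the generator $\sll_0$ of the difference $z=x-y$ of two particles moved by the noise satisfies
\[
\sll_0|z|^{-2s-2\alpha}=c\,|z|^{-2-2s},\qquad c>0 .
\]
The kernel on the left is locally integrable if $s<1-\alpha$, and the one on the right defines the $H^s$ seminorm. Thus a quadratic form which is bounded on $L^2$ grows at a rate which controls $H^s$.

Next let $\Omega$ be a slit disc. At distance $r$ from the tip the velocity is in general of size $r^{-1/2}$, even for bounded vorticity, so that it crosses a disc of radius $r$ in time $r^{3/2}$. The noise has diffusivity $r^{2\alpha}$ there and mixes the same disc in time $r^{2-2\alpha}$. It is the faster of the two exactly when $\alpha<1/4$.

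The proof works in each disc of a Whitney covering after rescaling to unit size. There the covariance of the noise is that of the plane plus a smooth remainder, uniformly over the covering. The main difficulty is to add the local estimates over infinitely many discs, since neither a trace theorem nor a Sobolev inequality is available in $\Omega$. We overcome it by arranging that every error term depends only on the oscillation of the solution in a disc. The resulting bounds are strong enough to compare two solutions directly in $L^2$.

The paper is organized as follows. Section 2 fixes notation and gives the estimates for the transport term. In Section 3 we construct the noise, describe its covariance in Theorem 3.1 and define solutions. Section 4 treats the linear equation with a given random drift; Theorem 4.1 contains most of the work. The main result is Theorem 5.1, and its consequences for large times are given in Theorem 6.1. The Appendix contains a bound for the Green's function and some inequalities for fractional norms.

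\medskip

For the deterministic equations Yudovich \cite{Y} proved uniqueness for bounded vorticity in smooth domains. G\'erard-Varet and Lacave \cite{GVL} proved existence on the domains considered here. The known uniqueness theorems for bounded vorticity on singular domains restrict either the boundary, as in \cite{LMW} (corners of angle at most $\pi/2$) and \cite{AN} (class $C^{1,\beta}$ with $\beta>1/2$), or both the boundary and the vorticity, as in \cite{HZ1,HZ2}. For unbounded vorticity in the plane, nonuniqueness was shown with a force by Vishik \cite{V} and without one in the recent preprints \cite{Co,HQSZ}.

The noise originates in \cite{Kr}. Coghi and Maurelli \cite{CM} discovered that it restores pathwise uniqueness for $L^p$ vorticity in $\R^2$. Their result was extended in \cite{JL} and then by Bagnara and Galeati \cite{BG} to all $\alpha\le1-1/p$; for $p=2$ this is, apart from the endpoint, the range which we obtain in smooth domains. The gain of $1-\alpha$ derivatives was established for passive scalars in \cite{GGM,DGP}, and for the Euler equations, together with dissipation of enstrophy, by Galeati, Luongo and Pappalettera \cite{GLP}; see \cite{LT} for the torus. These are the closest earlier works. All of them concern translation invariant noise on spaces without boundary. We borrow two ideas from them. The form in Lemma 4.2 is a localized version of the negative Sobolev norms of \cite{CM,GGM}, and the use in Section 4 of a mollifier adapted to $\sll_0$ follows \cite{DGP,GLP}.

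\section{Preliminaries}

The unit disc is $B$, and $tB'$ is the disc concentric with $B'$ and $t$ times as large. The norm and inner product in $L^2(\Omega)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

\begin{definition}
\emph{$\Omega$ is a bounded, open, connected subset of $\R^2$ whose complement has finitely many components $\Sigma_0,\dots,\Sigma_m$, none of them a point, with $\Sigma_0$ unbounded. Let $d(x)$ be the distance from $x$ to $\partial\Omega$ and let $\sg:L^2(\Omega)\to H^1_0(\Omega)$ be the inverse of $\Delta$. We call $\gamma\in(0,1)$ a boundary exponent for $\Omega$ if}
\begin{equation}\label{green}
|\sg w(x)|\le C\,d(x)^\gamma\|w\|,\qquad x\in\Omega,\ w\in L^2(\Omega).
\end{equation}
\end{definition}

Theorem 7.1 shows that $1/2$ is always a boundary exponent, and that every $\gamma<1$ is one under a uniform exterior disc condition. We fix a boundary exponent $\gamma$ and numbers $\alpha,s,\delta,q$ with
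\begin{equation}\label{param}
0<2\alpha<\gamma,\quad \tfrac12<s<1-\alpha,\quad 0<2\delta<\min\{2s-1,\gamma-2\alpha\},\quad q=2/\delta .
\end{equation}
Then $1-2\alpha-\delta>0$ and $q>4$. The conjugate exponent of $q$ is $q'$. Positive constants $C$ and $c$ may depend on $\Omega$, on these numbers, on the intensity of the noise and on any further quantities that we indicate.

We fix a Whitney covering by discs $B_j$, $j\ge1$, with centers $x_j\in\Omega$ and radii $r_j=d(x_j)/4$. The discs $\frac18B_j$ cover $\Omega$, each $B_j$ meets a bounded number of the others, and discs which meet have comparable radii. We write $\tilde v_j(x)=v(x_j+r_jx)$ for $x\in B$. There is a partition of unity $\varphi_j=\theta_j^2$ with $\theta_j\in C_c^\infty(\frac14B_j)$, $|\nabla^n\theta_j|\le C_nr_j^{-n}$ and $m_j\equiv\int\varphi_j\ge cr_j^2$. For $0\le\beta\le2$ define
\[
[v]_{\beta,j}=\inf_{c\in\R}\|\tilde v_j-c\|_{H^\beta(B)},\qquad
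\se_\beta(v)=\sum_jr_j^{2\alpha}[v]_{\beta,j}^2 ,
\]
and let $V^\beta$ be the separable Hilbert space with squared norm $\|v\|^2+\se_\beta(v)$. Clearly $\se_\beta\le C\se_{\beta'}$ for $\beta\le\beta'$, and $\se_1(v)$ is comparable to $\int d^{2\alpha}|\nabla v|^2$. The space $V^2$ contains the restrictions of all functions in $C^2(\R^2)$. A smooth connected $\Omega'\Subset\Omega$ meets only finitely many $B_j$, so that if $v_{\Omega'}$ is the mean of $v$ over $\Omega'$ then
\begin{equation}\label{poinc}
\|v-v_{\Omega'}\|_{H^\beta(\Omega')}\le C(\Omega')\,\se_\beta(v)^{1/2}.
\end{equation}

Next we describe the velocity. For $l=1,\dots,m$ choose $\chi_l\in C_c^\infty(\R^2)$ equal to one near $\Sigma_l$ and to zero near the other components. The sum $X=H^1_0(\Omega)+\operatorname{span}\{\chi_l\}$ is direct, because the $\Sigma_l$ have positive capacity, and $\|\nabla\cdot\|$ is a complete norm on it. Fix circulations $\Gamma\in\R^m$. For $\omega\in L^2(\Omega)$ let $u[\omega]=\nabla^\perp\psi$, where $\psi\in X$ is determined by
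\[
\int\nabla\psi\cdot\nabla\phi=-\int\omega\phi-\sum_l\Gamma_l\,\phi|_{\Sigma_l},\qquad\phi\in X .
\]
We call $u$ \emph{admissible} if $u=\nabla^\perp(\sg w+\sum_l\lambda_l\chi_l)$ with $w\in L^2(\Omega)$ and $\lambda\in\R^m$, and we then set $|u|_*=\|w\|+|\lambda|$. The field $u[\omega]$ is admissible with $w=\omega-\sum\lambda_l\Delta\chi_l$, and
\begin{equation}\label{bs}
|u[\omega]|_*\le C(\|\omega\|+|\Gamma|),\qquad |u[\omega]-u[\omega']|_*\le C\|\omega-\omega'\| .
\end{equation}

An admissible field is the locally finite sum of the compactly supported, divergence-free fields $u_0=\sum\lambda_l\nabla^\perp\chi_l$ and $u_i=\nabla^\perp(\varphi_i\sg w)$, $i\ge1$. By \eqref{green} and the interior $H^2$ estimate in $2B_j$,
\begin{equation}\label{uloc}
r_j\|u_i(x_j+r_j\,\cdot)\|_{H^1(B)}+r_j\|\tilde u_j\|_{H^1(B)}\le Cr_j^\gamma|u|_*,\qquad i\ge0,\ j\ge1 .
\end{equation}
We define the transport form by $b(u;v,\phi)=\sum_{i\ge0}\int v\,u_i\cdot\nabla\phi$.

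\begin{lemma}
Let $u$ be admissible.

\noindent{\rm(a)} If $v\in V^0$ and $\phi\in V^2$ then $|b(u;v,\phi)|\le C|u|_*\,\se_0(v)^{1/2}\se_2(\phi)^{1/2}$.

\noindent{\rm(b)} If $v,\phi\in V^s$ then each term of $b$ is defined by duality, $b(u;v,\phi)=-b(u;\phi,v)$ and
\begin{equation}\label{bbound}
|b(u;v,\phi)|\le C|u|_*\,\|v\|^\delta\,\se_s(v)^{(1-\delta)/2}\,\se_s(\phi)^{1/2}.
\end{equation}
In both cases the series converges absolutely.
\end{lemma}

\begin{proof}
No term changes when constants are subtracted from $v$ and $\phi$. For $i\ge1$ the $i$-th term is $\int_B\tilde v_i\,U\cdot\nabla\tilde\phi_i$, where $U$ has compact support and $\|U\|_{H^1}\le Cr_i^\gamma|u|_*$. Since $H^1(B)\subset L^4(B)$, it is at most $C|u|_*r_i^\gamma[v]_{0,i}[\phi]_{2,i}$. This gives (a), because $\gamma>2\alpha$.

For (b), the product rule $H^{3/2-s}\cdot H^{1/2}\subset H^{1-s}$ in the plane bounds the same term by $C|u|_*r_i^\gamma[v]_{1/2,i}[\phi]_{s,i}$. By \eqref{param} we have $(1-\delta)s>1/2$ and $\gamma>2\alpha+\delta$. Interpolation therefore gives
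\[
r_i^\gamma[v]_{1/2,i}[\phi]_{s,i}\le C\big(r_i[v]_{0,i}\big)^\delta\big(r_i^\alpha[v]_{s,i}\big)^{1-\delta}\,r_i^\alpha[\phi]_{s,i},
\]
and \eqref{bbound} follows from H\"older's inequality. In both parts the term $i=0$ is estimated in the same way using \eqref{poinc}. Each term is antisymmetric for smooth functions, and hence in general by density.
\end{proof}

Finally, we work on a filtered probability space satisfying the usual conditions, and we use two standard facts. Let $V\subset H$ be separable Hilbert spaces with dense, continuous inclusion.

\smallskip
\noindent(I) (\cite{LR}, Theorem 4.2.4.) Let $\mathbb A(t):V\to V^*$ and $(\mathbb B_k):V\to\ell^2(H)$ be linear, progressively measurable and uniformly bounded, with
\[
2\langle\mathbb Av,v\rangle+\sum\|\mathbb B_kv\|_H^2\le C\|v\|_H^2-c\|v\|_V^2 .
\]
Then $dv=(\mathbb Av+F)dt+\sum\mathbb B_kv\,dW^k$ has a solution with square integrable norm in $C([0,T];H)\cap L^2(0,T;V)$, provided that the initial value is square integrable in $H$ and $F$ is progressively measurable and square integrable in $V^*$.

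\smallskip
\noindent(II) (\cite{LR}, Theorem 4.2.5, and \cite{Ky}, Theorem 3.1.) Let $v$ be an It\^o process which is square integrable in $V$ and whose drift and diffusion coefficients are square integrable in $V^*$ and $\ell^2(H)$. Then It\^o's formula holds for $\|v\|_H^2$. It also holds for any functional on $H$ with continuous, locally bounded directional derivatives of orders one and two whose gradient maps $V$ into $V$ with linear growth and continuously into the weak topology.

\section{Construction of the Noise}

Complete $C_c^\infty(\Omega)$ in the norm $\|(-\Delta)^{1+\alpha/2}\psi\|_{L^2(\R^2)}$ and choose an orthonormal basis of functions $\psi_k\in C_c^\infty(\Omega)$. Fix an intensity $\kappa>0$ and set
\[
\sigma_k=\kappa\nabla^\perp\psi_k,\qquad Q(x,y)=\sum_k\sigma_k(x)\otimes\sigma_k(y),\qquad A(x)=Q(x,x).
\]
The covariance $Q$ does not depend on the basis. The stream function $\sum\psi_kW^k(1)$ is the zero-boundary fractional Gaussian field of order $2+\alpha$; see \cite{LSSW}, where its Markov decomposition, which underlies the next proof, is also discussed.

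\begin{theorem}
There is a constant $c_0>0$ such that the following hold with
\[
D(z)=c_0|z|^{2\alpha}\big[(1+2\alpha)I-2\alpha\,z\otimes z/|z|^2\big].
\]

\noindent{\rm(a)} $\sum_k|\sigma_k(x)-\sigma_k(y)|^2\le C|x-y|^{2\alpha}$ for all $x,y\in\R^2$.

\noindent{\rm(b)} $c\,d(x)^{2\alpha}I\le A(x)\le C\,d(x)^{2\alpha}I$ in $\Omega$.

\noindent{\rm(c)} The function $P(x,y)=Q(x,y)+\frac12D(x-y)$ is smooth in $B_j\times B_j$, and $|\nabla^nP|\le C_nr_j^{2\alpha-n}$ there for all $n\ge0$.
\end{theorem}

By (a) and Kolmogorov's criterion the field $\sum\sigma_kW^k(t)$ is H\"older continuous on $\R^2$ with every exponent less than $\alpha$. It vanishes outside $\Omega$.

\medskip
\noindent{\bf Proof of Theorem 3.1.} We may take $\kappa=1$. Fix $x_0\in\Omega$ and a nearest boundary point $x'$. The statements are invariant under translation and dilation, and our constants will not depend on $\Omega$, so we may assume that $x_0=0$ and $|x'|=1$. For real $p\in L^2(\R^2)$ let
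\[
Tp(x)=\frac1{2\pi}\int\big(e^{ix\cdot\eta}-e^{ix'\cdot\eta}\big)\,i\eta^\perp|\eta|^{-2-\alpha}\hat p(\eta)\,d\eta ,
\]
where the Fourier transform is unitary. The functions $p_k=(-\Delta)^{1+\alpha/2}\psi_k$ are orthonormal, and $Tp_k=\sigma_k$ because $\sigma_k(x')=0$. Complete them to an orthonormal basis of $L^2(\R^2)$ by functions $p_l'$. Parseval's identity gives
\begin{equation}\label{parseval}
Q(x,y)+\sum_lTp_l'(x)\otimes Tp_l'(y)=\tfrac12\big[D(x-x')+D(y-x')-D(x-y)\big],
\end{equation}
where
\[
D(z)=\frac1{2\pi^2}\int(1-\cos z\cdot\eta)\,\frac{\eta^\perp\otimes\eta^\perp}{|\eta|^{4+2\alpha}}\,d\eta .
\]
This matrix is positive, isotropic, divergence free and homogeneous of degree $2\alpha$, which forces the stated form. Part (a) and the upper bound in (b) follow from \eqref{parseval}. Also, $A(0)e\cdot e$ is the supremum of $(\nabla^\perp\psi(0)\cdot e)^2$ over $\psi\in C_c^\infty(\Omega)$ of unit norm. Taking $\psi\in C_c^\infty(B)$ gives the lower bound.

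Now let $p$ be orthogonal to all $p_k$. Then the distribution $N=(-\Delta)^{1+\alpha/2}p\in H^{-2-\alpha}$ vanishes in $B$. Split $\nabla Tp$ by a smooth cutoff at $|\eta|\approx1$. The low frequency part and all its derivatives are bounded by multiples of $\|p\|_{L^2}$. The high frequency part is the convolution of $N$ with a kernel which agrees with a Schwartz function outside $\frac14B$, so it obeys the same bounds in $\frac12B$. Since $|Tp(0)|\le C\|p\|_{L^2}$, we get $|\nabla^nTp|\le C_n\|p\|_{L^2}$ in $\frac12B$ for all $n\ge0$. Bessel's inequality gives $\sum_l|\nabla^nTp_l'|^2\le C_n$ there, and (c) follows from \eqref{parseval}. \qed

\medskip

The generators of one and of two particles moved by the noise are
\[
\sa=\tfrac12\dv(A\nabla\,\cdot),\qquad \sll=\sa_x+\sa_y+\sum_{a,b}Q^{ab}(x,y)\,\partial_{x_a}\partial_{y_b}.
\]
Since $Q$ is divergence free in each variable, $\sll$ is formally symmetric. A drift $u$ adds the operator $\su=u(x)\cdot\nabla_x+u(y)\cdot\nabla_y$. We also set $\sll_0=\frac12D(z):\nabla_z^2$, so that for a function of $r=|z|$
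\begin{equation}\label{radial}
\sll_0g=\frac{c_0}{2r}\big(r^{1+2\alpha}g'\big)' .
\end{equation}

When $B_j$ is mapped onto $B$, the operators $\sa$, $\sll$ and $\su$ become $r_j^{2\alpha-2}$ times operators $\tilde\sa$, $\tilde\sll$ and $\tilde\su$ of the same form. These have covariance $r_j^{-2\alpha}Q(x_j+r_jx,x_j+r_jy)$ and drift $U=r_j^{1-2\alpha}\tilde u_j$. By \eqref{uloc} and $\gamma>2\alpha$,
\begin{equation}\label{Uq}
\|U\|_{L^q(B)}\le C|u|_* .
\end{equation}

\begin{lemma}
Let $\theta\in C_c^\infty(B)$, let $g$ be $C^2$ away from the origin and let $K(x,y)=\theta(x)\theta(y)g(x-y)$. Then for $z=x-y\ne0$, and with a constant independent of $j$ and $g$,
\[
\big|\tilde\sll K-\theta(x)\theta(y)\sll_0g(z)\big|\le C(\theta)\big(|g|+|z||\nabla g|+|z|^2|\nabla^2g|\big)(z).
\]
\end{lemma}

\begin{proof}
Write $w=\theta(x)\theta(y)$, and let $Q$, $A$ and $P$ denote the rescaled coefficients. The derivatives of $P$ are then bounded independently of $j$, and $A(x)=P(x,x)$. Expanding $\tilde\sll(wg)$, we find that the coefficient of $g$ is bounded. The coefficient of $\nabla^2g$ is $w/2$ times
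\[
A(x)+A(y)-Q(x,y)-Q(y,x)=D(z)+O(|z|^2),
\]
because $P$ contributes a mixed second difference. The coefficient of $\nabla g$ is
\[
\big(A(x)-Q(y,x)\big)\nabla_xw-\big(A(y)-Q(x,y)\big)\nabla_yw+\tfrac w2\big(\dv A(x)-\dv A(y)\big).
\]
This equals $\frac12D(z)(\nabla_xw-\nabla_yw)+O(|z|)$. It is $O(|z|)$ because $\nabla_xw=\nabla_yw$ on the diagonal.
\end{proof}

The It\^o correction in \eqref{euler} is $\sa\omega$. Its weak form is
\[
a(v,\phi)=\tfrac12\sum_{i\ge1}\int v\,\dv(\varphi_iA\nabla\phi).
\]
Subtracting constants as in Lemma 2.2 and applying Theorem 3.1, we obtain
\begin{equation}\label{abound}
|a(v,\phi)|\le C\se_0(v)^{1/2}\se_2(\phi)^{1/2},\qquad \sum_k\langle v,\sigma_k\cdot\nabla\phi\rangle^2\le C\|v\|^2\se_1(\phi).
\end{equation}
For $v\in V^1$ we have $a(v,\phi)=-\frac12\int A\nabla v\cdot\nabla\phi$, which makes sense for all $\phi\in V^1$.

\begin{definition}
\emph{A solution of the linear equation with drift $u$, force $F$ and initial value $\xi_0$ is an adapted process $\xi$ with weakly continuous paths in $L^2(\Omega)$ such that $\int_0^T\se_0(\xi)\,dt<\infty$ almost surely for finite $T$, and such that for each $\phi\in V^2$, almost surely for all $t$,}
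\begin{align}\begin{split}\label{weak}
\langle\xi(t),\phi\rangle=\langle\xi_0,\phi\rangle&+\int_0^t\big[a(\xi,\phi)+b(u;\xi,\phi)+\langle F,\phi\rangle\big]dt'\\
&+\sum_k\int_0^t\langle\xi,\sigma_k\cdot\nabla\phi\rangle\,dW^k .
\end{split}\end{align}
\emph{A solution of \eqref{euler} is a process $\omega$ which solves the linear equation with $u=u[\omega]$ and $F=f$.}
\end{definition}

For $\phi\in C_c^\infty(\Omega)$ this is the usual It\^o formulation. Test functions which do not vanish at the wall express that no vorticity crosses it. For these $\sa\phi$ is not in general in $L^2$, and the condition on $\se_0$ is what gives \eqref{weak} a meaning. That condition involves no derivatives and restricts $\xi$ only near $\partial\Omega$.

\section{The Linear Equation}

In this section the drift is given. It may be random and may depend on the noise in any adapted way.

\begin{theorem}
Let $u$ be a progressively measurable admissible field on $[0,T]$ with $|u|_*\le\Lambda$, where $\Lambda$ is a constant. Let $\xi_0$ be $\mathcal F_0$-measurable. Let $F=f+H$, where $f$ and $H$ are progressively measurable with values in $L^2(\Omega)$ and $(V^s)^*$, and $|\langle H,\phi\rangle|\le h\,\se_s(\phi)^{1/2}$. Assume that
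\[
N\equiv\E\Big[\|\xi_0\|^2+\Big(\int_0^T\|f\|\,dt\Big)^2+\int_0^Th^2\,dt\Big]<\infty .
\]

\noindent{\rm(a)} The linear equation has a solution, and with a constant independent of $T$
\begin{equation}\label{lin}
\E\sup_{t\le T}\|\xi(t)\|^2+\E\int_0^T\se_s(\xi)\,dt\le C(\Lambda)N .
\end{equation}

\noindent{\rm(b)} If $H=0$ then almost surely $\|\xi(t)\|\le\|\xi_0\|+\int_0^t\|f\|$ for all $t$. If also $f=0$ and $\Theta\ge0$ is convex, then almost surely $\int\Theta(\xi(t))\le\int\Theta(\xi_0)$ for all $t$.

\noindent{\rm(c)} Any process which is a solution up to a stopping time $\tau\le T$ agrees with $\xi$ on $[0,\tau]$.
\end{theorem}

The gain of regularity in \eqref{lin} comes from the following lemma.

\begin{lemma}
Given $\Lambda$ there is a bounded symmetric operator $R$ on $L^2(\Omega)$ with $\se_\beta(Rv)\le C(\Lambda)\se_\beta(v)$ for $\beta=s$ and $\beta=1$, such that for $v\in V^1$ and $|u|_*\le\Lambda$
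\begin{equation}\label{coer}
2a(v,Rv)+\sum_k\langle\sigma_k\cdot\nabla v,R(\sigma_k\cdot\nabla v)\rangle+2b(u;v,Rv)\ge c(\Lambda)\,\se_s(v).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth and nonincreasing, equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$. For a number $\ep\in(0,\frac1{20})$ to be chosen, put
\[
g(r)=\int_r^\infty t^{-1-2\alpha-2s}\zeta(t/\ep)\,dt .
\]
This function vanishes for $r\ge\ep$. It satisfies $|g|+r|\nabla g|+r^2|\nabla^2g|\le Cr^{-2\alpha-2s}$ with $C$ independent of $\ep$, so it is integrable in the plane. By \eqref{radial},
\begin{equation}\label{sub}
\sll_0g\ge c_0s\,r^{-2-2s}\zeta(r/\ep).
\end{equation}

Fix $\theta\in C_c^\infty(\frac12B)$ with $0\le\theta\le1$ and $\theta=1$ on $\frac14B$. Let $K(x,y)=\theta(x)\theta(y)g(|x-y|)$ and
\[
\tilde Rv(x)=\int K(x,y)\big(v(x)-v(y)\big)dy=\theta\,(g*\theta)\,v-\theta\,g*(\theta v).
\]
The operator $\tilde R$ is symmetric, annihilates constants and is bounded on $H^\beta(B)$ for $0\le\beta\le1$. Its values are supported in $\frac12B$. Let $R_j$ be $\tilde R$ transplanted to $B_j$ and let $R=\sum R_j$. By bounded overlap $R$ has the stated mapping properties, and for $v\in V^1$ the series $\sum R_jv$ converges in $V^1$.

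We claim that the contribution of $R_j$ to the left side of \eqref{coer} is
\begin{equation}\label{twopt}
\tfrac12r_j^{2\alpha}\iint(\tilde\sll K+\tilde\su K)\,|\tilde v_j(x)-\tilde v_j(y)|^2dx\,dy .
\end{equation}
Write $v|_y^x=v(x)-v(y)$. For smooth $v$,
\[
\sll\big(v|_y^x\big)^2=2\,v|_y^x\,(\sa v)|_y^x+\sum_k\big((\sigma_k\cdot\nabla v)|_y^x\big)^2,\qquad
\su\big(v|_y^x\big)^2=2\,v|_y^x\,(u\cdot\nabla v)|_y^x .
\]
If $K$ is smooth, the claim follows by rescaling, multiplying by $K$ and integrating by parts. It extends to $v\in H^1(B_j)$ by density. For our kernel, replace $g$ by $g(r)(1-\zeta(r/\rho))$ and let $\rho\to0$. These functions tend to $g$ in $L^1$, so the operators converge in norm on $L^2$ and on $H^1$. The integrals \eqref{twopt} converge by dominated convergence, because uniformly in $\rho$, and for $|z|<\ep$,
\[
|\tilde\sll K|\le C|z|^{-2-2s},\qquad|\tilde\su K|\le C\big(|U(x)|+|U(y)|\big)|z|^{-1-2\alpha-2s}.
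\]
The second bound is integrable against $|\tilde v_j(x)-\tilde v_j(y)|^2$ by Lemma 7.2(b). This proves the claim.

For a disc $B'$ let $I(v;B',\ep)$ be the integral of $|v(x)-v(y)|^2|x-y|^{-2-2s}$ over the pairs $x,y\in B'$ with $|x-y|<\ep$. By \eqref{sub} and Lemma 3.2, the part of the integral in \eqref{twopt} which involves $\tilde\sll$ is at least
\[
c_0s\,I(\tilde v_j;\tfrac14B,\ep/2)-C\ep^{2-2\alpha}I(\tilde v_j;B,\ep).
\]
By \eqref{Uq} and Lemma 7.2(b), the part which involves $\tilde\su$ is in absolute value at most
\[
C\Lambda\,I(\tilde v_j;B,4\ep)\int_{|z|<\ep}|z|^{-1-2\alpha-\delta}dz= C\Lambda\,\ep^{1-2\alpha-\delta}I(\tilde v_j;B,4\ep).
\]
We multiply by $r_j^{2\alpha}$ and sum over $j$. By the first inequality in Lemma 7.2(a), the errors total at most half of the main term if $\ep$ is small, depending on $\Lambda$. The second inequality there gives \eqref{coer}.
\end{proof}

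\noindent{\bf Proof of Theorem 4.1.}

\medskip
\noindent{\bf Step 1: A viscous approximation.} For $\nu\in(0,1)$ replace $a$ in \eqref{weak} by $(1+\nu)a$, and replace $f$ by zero whenever $\|f\|>1/\nu$. For $v\in V^1$ we have $b(u;v,v)=0$ and
\[
2(1+\nu)a(v,v)+\sum_k\|\sigma_k\cdot\nabla v\|^2=-\nu\int A\nabla v\cdot\nabla v\le-c\nu\,\se_1(v).
\]
Fact (I) with $V=V^1$ therefore provides a solution $\xi^\nu$. Since $\langle v,\sigma_k\cdot\nabla v\rangle=0$, It\^o's formula for its norm has no martingale term:
\begin{equation}\label{energy}
\|\xi^\nu(t)\|^2+\nu\int_0^t\!\!\int A\nabla\xi^\nu\cdot\nabla\xi^\nu=\|\xi_0\|^2+2\int_0^t\langle F,\xi^\nu\rangle ,
\end{equation}
where $F$ now denotes the truncated force. Set
\[
X=\E\sup_{t\le T}\|\xi^\nu\|^2+\nu\,\E\int_0^T\se_1(\xi^\nu),\qquad Y=\E\int_0^T\se_s(\xi^\nu).
\]
Both are finite, and \eqref{energy} gives $X\le C(N+\sqrt{NY})$.

Next apply (II) to $\langle\xi^\nu,R\xi^\nu\rangle$. The quadratic variation of the stochastic integral is at most $C\sup\|\xi^\nu\|^2\int\se_1(\xi^\nu)$, so that integral has mean zero. The drift is the left side of \eqref{coer} plus $2\nu a(\xi^\nu,R\xi^\nu)+2\langle F,R\xi^\nu\rangle$. Lemma 4.2 thus gives
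\[
Y\le C(\Lambda)\big(X+\sqrt{NX}+\sqrt{NY}\big).
\]
Together the two inequalities show that $X+Y\le C(\Lambda)N$.

If $H=0$ then \eqref{energy} gives the first bound in (b) for $\xi^\nu$. If $F=0$, let $\Theta$ be convex and $C^2$ with $\Theta''$ bounded, and apply (II) to $\int\Theta(\xi^\nu)$. The transport and martingale terms vanish, because $u_i$ and $\sigma_k$ are divergence free with compact support. The remaining terms add up to $-\frac\nu2\int\Theta''A\nabla\xi^\nu\cdot\nabla\xi^\nu\le0$. This gives the second bound in (b) for such $\Theta$.

\medskip
\noindent{\bf Step 2: Proof of (a) and (b).} The processes $\xi^\nu$ are bounded in the Hilbert space of progressively measurable, square integrable $V^s$-valued processes. Along a sequence $\nu\to0$ they converge weakly to a limit $\xi$. Suitable convex combinations converge to $\xi$ strongly and almost everywhere. By \eqref{bbound} and \eqref{abound}, $\xi$ satisfies \eqref{weak} for almost every $t$, almost surely. The bounds of Step 1 are convex, so they pass to $\xi$ with the supremum in time replaced by the essential supremum.

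The right side of \eqref{weak} is continuous in $t$. Using a countable subset of $V^2$ which is dense in $L^2$, we obtain an adapted, weakly continuous version of $\xi$. For this version the bounds hold at all times by weak lower semicontinuity. A general convex $\Theta\ge0$ is an increasing limit of nonnegative convex Lipschitz functions, and these are uniform limits of functions of the kind used in Step~1. This proves (a) and (b).

\medskip
\noindent{\bf Step 3: Interior regularity and a local energy inequality.} By linearity, (c) amounts to showing that a solution $\xi$ on $[0,\tau]$ with $\xi_0=0$ and $F=0$ vanishes. We stop when $\|\xi\|$ or $\int\se_0(\xi)$ first exceeds $n$. We may thus assume that both are bounded by a constant on $[0,\tau]$, and it suffices to prove that $\E\|\xi(\tau)\|^2=0$. Constants in the rest of the proof depend on $\Lambda$.

Fix $j$ and write $\tilde\xi=\tilde\xi_j$. It\^o's product rule applied to \eqref{weak} gives
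\begin{equation}\label{pair}
r_j^{2-2\alpha}\,\E\iint K\,\tilde\xi(\tau,x)\tilde\xi(\tau,y)=\E\int_0^\tau\!\!\iint(\tilde\sll K+\tilde\su K)\,\tilde\xi(x)\tilde\xi(y)
\end{equation}
when $K(x,y)$ is a product of two functions in $C_c^\infty(B)$. By density \eqref{pair} holds for all $K\in H^2(B\times B)$ of compact support. Indeed $\tilde\sll$ has bounded coefficients, $U\in L^4(B)$, and $H^1\subset L^4$ in four dimensions.

Let $\mu\in C_c^\infty(\frac12B)$ be nonnegative, radial, nonincreasing and not identically zero. Set
\[
\Psi=\mu*\mu,\qquad \Phi(r)=-\int_r^\infty t^{-2\alpha}\Psi'(t)\,dt .
\]
Then $\Phi\ge0$ is supported in $B$, and we normalize $\mu$ so that $\int\Phi=1$. We have $|\nabla\Phi|\le Cr^{1-2\alpha}$ and $|\nabla^2\Phi|\le Cr^{-2\alpha}$. Hence $\Phi\in H^2(\R^2)$ and $|\hat\Phi(\eta)|\le C(1+|\eta|)^{-2}$. With $\Phi_\rho=\rho^{-2}\Phi(\cdot/\rho)$, and likewise for $\Psi$ and $\mu$, formula \eqref{radial} gives
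\[
\sll_0\Phi_\rho=\tfrac12c_0\rho^{2\alpha}\Delta\Psi_\rho .
\]

Let $\theta$ be smooth with compact support in a disc $B'\subset B$. We take $K=\theta(x)\theta(y)\Phi_\rho(x-y)$ for small $\rho$ and put $v=\theta\tilde\xi$. By Lemma 3.2 the symmetric kernel $J_\rho=\tilde\sll K-\theta(x)\theta(y)\sll_0\Phi_\rho$ is bounded by $C\rho^{-2}$, and it is supported where $|x-y|\le\rho$. Since $U$ is divergence free, \eqref{pair} becomes
\begin{equation}\label{moll}
r_j^{2-2\alpha}\,\E\int v(\tau)\,\Phi_\rho*v(\tau)+\tfrac12c_0\rho^{2\alpha}\,\E\int_0^\tau\|\nabla\mu_\rho*v\|_{L^2}^2=\E\int_0^\tau(T_1+T_2+T_3),
\end{equation}
where
\begin{align*}
T_1&=\iint J_\rho\,\tilde\xi(x)\tilde\xi(y),\qquad T_2=2\int\tilde\xi\,(U\cdot\nabla\theta)\,\Phi_\rho*v,\\
T_3&=2\int(v-\Phi_\rho*v)\,U\cdot\nabla\Phi_\rho*v .
\end{align*}

Let $0\le\beta\le s$ and $1/\bar q=1/2-1/q$. The embedding $\dot H^\delta\subset L^{\bar q}$ and the bound for $\hat\Phi$ give
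\[
\|\Phi_\rho*v\|_{L^{\bar q}}\le C(1+\rho^{\beta-\delta})\|v\|_{H^\beta},\qquad
\|\nabla\Phi_\rho*v\|_{L^{\bar q}}\le C\rho^{\beta-1-\delta}\|v\|_{H^\beta}.
\]
Also $\|v-\Phi_\rho*v\|_{L^2}\le C\rho^\beta\|v\|_{H^\beta}$. Using \eqref{Uq} we conclude that
\begin{equation}\label{Tbounds}
|T_1|+|T_2|\le C(1+\rho^{\beta-\delta})\|\tilde\xi\|^2_{H^\beta(B')},\qquad|T_3|\le C\rho^{2\beta-1-\delta}\|\tilde\xi\|_{H^\beta(B')}^2 .
\end{equation}
Therefore
\[
\E\int_0^\tau\|\nabla\mu_\rho*v\|_{L^2}^2\le C\rho^{-2\alpha}\big(1+\rho^{2\beta-1-\delta}\big)\,\E\Big[\|\tilde\xi(\tau)\|^2_{L^2(B)}+\int_0^\tau\|\tilde\xi\|^2_{H^\beta(B')}\Big].
\]
Multiply by $\rho^{1-2\beta'}$ and integrate over small $\rho$. By Plancherel's theorem the left side then controls the part of $\E\int_0^\tau\|v\|^2_{H^{\beta'}}$ coming from $|\eta|\ge1$. On the right, the integral in $\rho$ converges if
\[
\beta'<\min\{1-\alpha,\ \beta+\tfrac12(1-2\alpha-\delta)\}.
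\]
Starting from $\beta=0$ and shrinking the disc finitely many times, we obtain
\begin{equation}\label{interior}
\E\int_0^\tau\|\tilde\xi_j\|^2_{H^s(\frac12B)}\le C\,\E\Big[\|\tilde\xi_j(\tau)\|^2_{L^2(B)}+\int_0^\tau\|\tilde\xi_j\|_{L^2(B)}^2\Big]
\end{equation}
with $C$ independent of $j$. Since $H^s\subset L^4$, it follows that
\begin{equation}\label{L4}
\E\int_0^\tau\sum_jr_j^2\|\tilde\xi_j\|^2_{L^4(\frac12B)}<\infty .
\end{equation}

Now let $\theta$ be the rescaling of $\theta_j$, and let $\rho\to0$ in \eqref{moll} as in the commutator argument of \cite{DL}. By \eqref{Tbounds} with $\beta=s$ and \eqref{interior}, dominated convergence applies. We get $T_3\to0$, because $2s-1-\delta>0$, and $T_2\to\int\tilde\xi^2\,U\cdot\nabla\theta^2$. By the symmetry of $J_\rho$,
\[
T_1=\int\tilde\xi(x)^2\Big(\int J_\rho\,dy\Big)dx-\tfrac12\iint J_\rho\,|\tilde\xi(x)-\tilde\xi(y)|^2 ,
\]
and the last term tends to zero. All terms of $\tilde\sll K$ except $\tilde\sa_xK$ are divergences in $y$. Hence
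\[
\int J_\rho\,dy=\tilde\sa(\theta\,\Phi_\rho*\theta)-\tfrac12c_0\rho^{2\alpha}\theta\,\Psi_\rho*\Delta\theta\to\tilde\sa(\theta^2)
\]
uniformly. We discard the nonnegative second term in \eqref{moll} and return to the original variables. With $\sbb=\sa+u\cdot\nabla$ the result is
\begin{equation}\label{lei}
\E\int\varphi_j\,\xi(\tau)^2\le\E\int_0^\tau\!\!\int\xi^2\,\sbb\varphi_j .
\end{equation}

\medskip
\noindent{\bf Step 4: Summation up to the boundary.} Although $\sum\sbb\varphi_j=0$, the series of the right sides of \eqref{lei} need not converge absolutely. We therefore separate the local means $\bar\xi_j=m_j^{-1}\langle\xi,\varphi_j\rangle$ from the oscillations about them. Note that $\|\tilde\xi_j-\bar\xi_j\|_{L^2(B)}\le C[\xi]_{0,j}$. It\^o's formula gives
\begin{equation}\label{single}
\E\,m_j\bar\xi_j(\tau)^2=\E\int_0^\tau\Big[2\bar\xi_j\int\xi\,\sbb\varphi_j+n_j\Big],
\end{equation}
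where
\[
n_j=m_j^{-1}\sum_k\langle\xi-\bar\xi_j,\sigma_k\cdot\nabla\varphi_j\rangle^2\le Cr_j^{2\alpha}[\xi]_{0,j}^2 .
\]
Since $\int\sbb\varphi_j=0$, subtracting \eqref{single} from \eqref{lei} yields
\begin{equation}\label{osc}
\E\int\varphi_j\big(\xi(\tau)-\bar\xi_j(\tau)\big)^2\le\E\int_0^\tau\Big[\int(\xi-\bar\xi_j)^2\sbb\varphi_j-n_j\Big].
\end{equation}

The means are treated all at once. Let $\mathsf h$ be the space of sequences $e$ with $\sum m_je_j^2<\infty$, and let $Se=\sum e_j\varphi_j$. Let $\mathsf v\subset\mathsf h$ be the dense subspace with squared norm $\|e\|_{\mathsf h}^2+\se_2(Se)$. If $\frac14B_i$ meets $B_j$ then $|B_i\cap B_j|\ge cr_j^2$, and so $|\bar\xi_i-\bar\xi_j|\le C([\xi]_{0,i}+[\xi]_{0,j})$. Since $S\bar\xi-\bar\xi_j=\sum_i(\bar\xi_i-\bar\xi_j)\varphi_i$, it follows that
\begin{equation}\label{Sbound}
\|\bar\xi\|_{\mathsf h}\le\|\xi\|,\qquad\se_2(S\bar\xi)\le C\se_0(\xi).
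\end{equation}

Moreover $(\bar\xi,e)_{\mathsf h}=\langle\xi,Se\rangle$, and $Se$ is an allowed test function for $e\in\mathsf v$. Thus \eqref{weak} shows that $\bar\xi$ is an It\^o process for the pair $\mathsf v\subset\mathsf h$. Its drift is square integrable in $\mathsf v^*$ by \eqref{abound} and Lemma 2.2(a), and its diffusion coefficient has squared norm $\sum n_j$. After time $\tau$ we continue it by the semigroup generated by the form $(\cdot,\cdot)_{\mathsf v}$, so that (II) applies. We obtain
\begin{equation}\label{means}
\E\sum_jm_j\bar\xi_j(\tau)^2=\E\int_0^\tau\Big[2\sum_{i\ge0}\int\xi\,\sbb_i(S\bar\xi)+\sum_jn_j\Big],
\end{equation}
where $\sbb_0=u_0\cdot\nabla$ and $\sbb_i=\frac12\dv(\varphi_iA\nabla\,\cdot)+u_i\cdot\nabla$ for $i\ge1$. Note that $\sbb=\sum\sbb_i$.

For each $j$ only a bounded number of the $\sbb_i\varphi_j$ are nonzero. By \eqref{uloc},
\begin{align*}
\int(\xi-\bar\xi_j)^2|\sbb_i\varphi_j|&\le Cr_j^{2\alpha}[\xi]_{0,j}^2+Cr_j^\gamma\|\tilde\xi_j-\bar\xi_j\|_{L^{2q'}(\frac12B)}^2\\
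&\le Cr_j^{2\alpha}[\xi]_{0,j}^2+Cr_j^2\|\tilde\xi_j\|^2_{L^4(\frac12B)} .
\end{align*}
In the second line we used $\|\cdot\|_{L^{2q'}}\le\|\cdot\|_{L^2}^{1-\delta}\|\cdot\|_{L^4}^\delta$ and $\gamma>2\alpha+2\delta$. By \eqref{L4} the sum over $i$ and $j$ is integrable, so we may sum over $j$ first. For fixed $i$ this sum is finite. Since $\sbb_i1=0$ and $\int\sbb_i\varphi_j=0$,
\[
\sum_j\int(\xi-\bar\xi_j)^2\sbb_i\varphi_j=-2\int\xi\,\sbb_i(S\bar\xi).
\]
When we add \eqref{means} to the sum of \eqref{osc} over $j$, the right sides therefore cancel exactly. The left sides add up to $\E\|\xi(\tau)\|^2$, which is thus zero. This proves (c). \qed

\section{Existence and Uniqueness}

We can now prove the main result. For data $\omega_0$ and $f$ we write $M(t)=\|\omega_0\|+\int_0^t\|f\|$.

\begin{theorem}
Let $\Omega$ be as in {\rm Definition 2.1}, with boundary exponent $\gamma$, and let the noise be that of {\rm Section 3} with $0<\alpha<\gamma/2$ and any intensity $\kappa>0$. Let $\omega_0\in L^2(\Omega)$, $f\in L^1_{\rm loc}([0,\infty);L^2(\Omega))$ and $\Gamma\in\R^m$ be deterministic.

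\noindent{\rm(a)} On any filtered probability space carrying the Brownian motions $W^k$, equation \eqref{euler} has exactly one solution on $[0,\infty)$ in the sense of {\rm Definition 3.3}. It is adapted to the filtration of the $W^k$.

\noindent{\rm(b)} Almost surely $\|\omega(t)\|\le M(t)$ for all $t$. If $M(T)\le M$, then for every $s\in(\frac12,1-\alpha)$
\[
\E\int_0^T\se_s(\omega)\,dt\le C(M,\Gamma)\,M^2 .
\]

\noindent{\rm(c)} If $\omega'$ is the solution with data $\omega_0',f'$ and the same $\Gamma$, and if $M(T),M'(T)\le M$, then
\[
\E\sup_{t\le T}\|\omega-\omega'\|^2\le C(M,\Gamma,T)\Big[\|\omega_0-\omega_0'\|^2+\Big(\int_0^T\|f-f'\|\,dt\Big)^2\Big].
\]
\end{theorem}

\noindent{\bf Proof.} We fix $T$ and $M$, and let constants depend on $M$ and $\Gamma$.

\medskip
\noindent{\bf Step 1: Every solution satisfies (b).} Let $\omega$ be a solution and let $n>\|\omega_0\|$. Let $\tau_n$ be the smaller of $T$ and the first time that $\|\omega\|$ exceeds $n$. By \eqref{bs}, Theorem 4.1 applies to the drift which equals $u[\omega]$ up to $\tau_n$ and zero afterwards. Its parts (b) and (c) show that $\|\omega(t)\|\le M(t)$ for $t\le\tau_n$. Weakly continuous paths are bounded, so almost surely $\tau_n=T$ for large $n$. Thus the bound holds on $[0,T]$. Theorem 4.1 now applies to the drift $u[\omega]$ itself, with $\Lambda=C(M+|\Gamma|)$, and \eqref{lin} gives the second bound in (b).

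\medskip
\noindent{\bf Step 2: An estimate for differences.} Let $w$ and $w'$ be adapted, weakly continuous processes on $[t_0,t_1]\subset[0,T]$ with norms at most $M$. Let $\xi$ and $\xi'$ solve the linear equations on this interval with drifts $u[w],u[w']$ and forces $f,f'$, and assume that $\|\xi'\|\le M$. We claim that
\begin{align}\begin{split}\label{diff}
\E\sup\|\xi-\xi'\|^2\le{}& C\,\E\|\xi(t_0)-\xi'(t_0)\|^2+C\Big(\int_{t_0}^{t_1}\|f-f'\|\Big)^2\\
&+C(t_1-t_0)^\delta\,\E\sup\|w-w'\|^2 ,
\end{split}\end{align}
where the suprema are over $[t_0,t_1]$.

The difference $\xi-\xi'$ solves the linear equation with drift $u[w]$ and force $f-f'+H$, where $\langle H,\phi\rangle=b(u[w]-u[w'];\xi',\phi)$. By \eqref{bs} and \eqref{bbound} we may take $h^2=CYe$, where
\[
Y(t)=\sup_{[t_0,t]}\|w-w'\|^2,\qquad e(t)=\se_s(\xi'(t))^{1-\delta}.
\]
In view of Theorem 4.1 it remains to bound $\E\int Ye$.

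Fix $t\in[t_0,t_1]$ and an event in $\mathcal F_t$. The product of $\xi'$ with the indicator of this event solves a linear equation on $[t,t_1]$. Applying \eqref{lin} to it, we find that $\E[\int_t^{t_1}\se_s(\xi')\,|\,\mathcal F_t]\le C$. H\"older's inequality then gives
\begin{equation}\label{bmo}
\E\Big[\int_t^{t_1}e\ \Big|\ \mathcal F_t\Big]\le C(t_1-t_0)^\delta .
\end{equation}

We finish with a standard argument for increasing processes. On each interval of a partition of $[t_0,t_1]$ replace $Y$ by its value at the left endpoint. The resulting step function is a sum of nonnegative jumps, each measurable at the time when it occurs. By \eqref{bmo} the expectation of its integral against $e$ is at most $C(t_1-t_0)^\delta\,\E Y(t_1)$. As the mesh tends to zero these step functions converge to $Y$ for almost every $t$. Fatou's lemma gives the same bound for $\E\int Ye$, and \eqref{diff} follows.

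\medskip
\noindent{\bf Step 3: Proofs of (a) and (c).} Divide $[0,T]$ into finitely many intervals $[t_0,t_1]$ on which the last coefficient in \eqref{diff} is at most $1/2$. Given two solutions of \eqref{euler}, Step 1 allows us to take $w=\xi=\omega$ and $w'=\xi'=\omega'$. The last term in \eqref{diff} is then absorbed into the left side. Induction over the intervals proves (c), and in particular uniqueness.

For existence we work in the augmented filtration of the $W^k$. Suppose that a solution has been constructed up to $t_0$. The adapted, weakly continuous processes $w$ on $[t_0,t_1]$ with $\|w(t)\|\le M(t)$ form a complete metric space with distance $(\E\sup\|w-w'\|^2)^{1/2}$. Map $w$ to the solution of the linear equation with drift $u[w]$, force $f$ and initial value $\omega(t_0)$. This map sends the space into itself by Theorem 4.1(b), and it is a contraction by \eqref{diff}. Its fixed point continues the solution to $t_1$.

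We reach $T$ in finitely many steps, and $T$ is arbitrary. The process so obtained remains a solution in any larger filtration for which the $W^k$ are Brownian motions. \qed

\section{An Application to Large-Time Behavior}

Smooth solutions of the unforced Euler equations conserve the enstrophy $\|\omega\|^2$, and formally so does \eqref{euler}. We show that the solution of Theorem 5.1 instead loses all the enstrophy that conservation of total vorticity allows. Let $\bar\omega$ be the mean of $\omega_0$ over $\Omega$.

\begin{theorem}
Let $\omega$ be the solution of {\rm Theorem 5.1} with $f=0$.

\noindent{\rm(a)} For $1\le p\le\infty$, almost surely $\|\omega(t)\|_{L^p}\le\|\omega_0\|_{L^p}$ for all $t$.

\noindent{\rm(b)} As $t\to\infty$, $\omega(t)\to\bar\omega$ in $L^2(\Omega)$ almost surely.

\noindent{\rm(c)} If $\Omega$ is a Lipschitz domain then $\E\|\omega(t)-\bar\omega\|^2\le Ce^{-ct}\|\omega_0-\bar\omega\|^2$, with constants depending on $\|\omega_0\|$ and $\Gamma$.
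\end{theorem}

\begin{proof}
Part (a) follows from Theorem 4.1(b). Taking $\phi=1$ in \eqref{weak} shows that $\xi=\omega-\bar\omega$ has mean zero. Constants solve the unforced linear equation, hence so does $\xi$. Theorem 4.1, applied from time $t$, gives
\begin{equation}\label{tail}
\sup_{t'\ge t}\|\xi(t')\|\le\|\xi(t)\|,\qquad\E\int_t^\infty\se_s(\xi)\le C\,\E\|\xi(t)\|^2 .
\end{equation}

Given $\ep>0$, choose $L$ with $\|(|\xi(0)|-L)_+\|<\ep$. Then choose a smooth connected $\Omega'\Subset\Omega$ with $|\Omega'|\ge|\Omega|/2$ and $L^2|\Omega\setminus\Omega'|<\ep^2$. Theorem 4.1(b) with $\Theta(y)=(|y|-L)_+^2$ shows that $\|\xi(t)\|_{L^2(\Omega\setminus\Omega')}\le2\ep$ for all $t$. Since $\xi$ has mean zero, \eqref{poinc} gives
\[
\|\xi(t)\|\le4\ep+C(\Omega')\,\se_s(\xi(t))^{1/2}.
\]
By the second inequality in \eqref{tail} we conclude that $\liminf\E\|\xi(t)\|^2=0$. The first inequality then yields (b).

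On a Lipschitz domain, $\inf_c\|\phi-c\|\le C\|d\,\nabla\phi\|$ for $\phi\in V^1$ by \cite{BS}. We apply this to the function $\phi=S\bar\xi$ of Section 4. By \eqref{Sbound} and the bound $\|\xi-S\bar\xi\|^2\le C\sum r_j^2[\xi]_{0,j}^2$ we get $\|\xi\|^2\le C\se_0(\xi)$. The nonincreasing function $y(t)=\E\|\xi(t)\|^2$ therefore satisfies $\int_t^\infty y\le Cy(t)$, which implies (c).
\end{proof}

\section{Appendix: Estimates Near the Boundary}

The first result is a classical consequence of Koebe's theorem. We include the short proof.

\begin{theorem}
Let $\Omega$ be as in {\rm Definition 2.1}. Then \eqref{green} holds with $\gamma=1/2$. If every boundary point lies on the boundary of a disc of fixed radius which is disjoint from $\Omega$, then \eqref{green} holds for every $\gamma<1$.
\end{theorem}

\begin{proof}
It suffices to bound the positive Green's function by $Ct^{-\gamma}$, where $t=|x-y|/d(x)$, since $|x-y|^{-\gamma}$ is square integrable on $\Omega$. Recall that Green's functions increase with the domain.

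In a simply connected proper subdomain of the plane the Green's function is $(2\pi)^{-1}\log\coth(\varrho/2)$, where $\varrho$ is the hyperbolic distance. By Koebe's theorem the hyperbolic density is at least $1/(2d)$. Hence $\varrho\ge\frac12\log(1+t)$, and
\begin{equation}\label{koebe}
G(x,y)\le\frac1{2\pi}\log\Big(1+\frac2{\sqrt{1+t}-1}\Big)\le Ct^{-1/2}.
\end{equation}

For our domain we may assume that $d(x)$ is small, since otherwise we can compare with a large disc. Let $x'\in\Sigma_l$ be a boundary point nearest to $x$. If $l=0$ we apply \eqref{koebe} to $\R^2\setminus\Sigma_0$. If $l\ge1$ we choose $x^*\in\Sigma_l$ with $|x-x^*|\ge\frac12\operatorname{diam}\Sigma_l$ and apply \eqref{koebe} to the image of the complement of $\Sigma_l$ in the Riemann sphere under $z\mapsto1/(z-x^*)$. This map multiplies $|x-x'|$ by at most $C$ and $|x-y|$ by at least $c$, for $y\in\Omega$. The bound with $\gamma=1/2$ follows.

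Under the exterior disc condition we compare with the exterior of the disc at $x'$. If that disc has center $0$ and radius $r_0$, its Green's function is
\[
\frac1{4\pi}\log\Big(1+\frac{(|x|^2-r_0^2)(|y|^2-r_0^2)}{r_0^2|x-y|^2}\Big)\le\frac1{4\pi}\log\big(1+C(t^{-1}+t^{-2})\big)\le Ct^{-\gamma}.\qedhere
\]
\end{proof}

The last result concerns the truncated seminorms
\[
I(v;B',\ep)=\iint_{x,y\in B',\ |x-y|<\ep}\frac{|v(x)-v(y)|^2}{|x-y|^{2+2s}}\,dx\,dy
\]
used in Lemma 4.2.

\begin{lemma}
{\rm(a)} Let $0<\ep<\frac1{20}$ and $I_\ep=\sum_jr_j^{2\alpha}I(\tilde v_j;\frac14B,\ep/2)$. Then
\[
\sum_jr_j^{2\alpha}I(\tilde v_j;B,4\ep)\le CI_\ep,\qquad\se_s(v)\le C(\ep)I_\ep ,
\]
where the first constant is independent of $\ep$.

\noindent{\rm(b)} If $v\in H^s(B)$, $U\in L^q(B)$ and $|z|<\frac1{20}$, then
\[
\int_{\frac12B}\big(|U(x)|+|U(x+z)|\big)|v(x+z)-v(x)|^2dx\le C\|U\|_{L^q(B)}|z|^{2s-\delta}I(v;B,4|z|).
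\]
\end{lemma}

\begin{proof}
Since $B$ is convex, an increment of $v$ by $nz$ is a sum of $n$ increments by $z$ within $B$. This gives
\begin{equation}\label{chain}
I(v;B,n\ep)\le n^{2-2s}I(v;B,\ep)
\end{equation}
for positive integers $n$. Let $x,y\in B_j$ with $|x-y|<c\ep r_j$, and choose $i$ with $x\in\frac18B_i$. The radii $r_i$ and $r_j$ are comparable. If $c$ is small it follows that $x,y\in\frac14B_i$ and $|x-y|<\ep r_i/2$. By bounded overlap, $\sum_jr_j^{2\alpha}I(\tilde v_j;B,c\ep)\le CI_\ep$. Both inequalities in (a) now follow from \eqref{chain}, because $[v]_{s,j}^2\le CI(\tilde v_j;B,2)$.

For (b), cover $\frac12B$ by discs of radius $|z|$ whose doubles $B'$ lie in $B$ and have bounded overlap. Since $2q'<4<2/(1-s)$, the rescaled Sobolev--Poincar\'e inequality gives
\[
\|v-v_{B'}\|^2_{L^{2q'}(B')}\le C|z|^{2s-\delta}I(v;B',4|z|).
\]
Apply H\"older's inequality in each disc and sum over the discs.
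\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agrawal and A. R. Nahmod, \emph{Uniqueness of the 2D Euler equation on rough domains}, arXiv preprint (2023).

\bibitem{BG} M. Bagnara and L. Galeati, \emph{Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise}, arXiv:2601.05982.

\bibitem{BS} H. P. Boas and E. J. Straube, \emph{Integral inequalities of Hardy and Poincar\'e type}, Proc. Amer. Math. Soc. \textbf{103} (1988), 172--176.

\bibitem{CM} M. Coghi and M. Maurelli, \emph{Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity}, Nonlinearity \textbf{39} (2026); arXiv:2308.03216.

\bibitem{Co} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

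\bibitem{DGP} T. D. Drivas, L. Galeati and U. Pappalettera, \emph{Anomalous dissipation and regularization in isotropic Gaussian turbulence}, arXiv:2509.10211.

\bibitem{GGM} L. Galeati, F. Grotto and M. Maurelli, \emph{Anomalous regularization in Kraichnan's passive scalar model}, arXiv:2407.16668.

\bibitem{GLP} L. Galeati, E. Luongo and U. Pappalettera, \emph{Anomalous properties of 2D active scalars perturbed by rough transport noise}, arXiv:2609.25897.

\bibitem{GVL} D. G\'erard-Varet and C. Lacave, \emph{The two-dimensional Euler equations on singular domains}, Arch. Ration. Mech. Anal. \textbf{209} (2013), 131--170.

\bibitem{HZ1} Z. Han and A. Zlato\v s, \emph{Euler equations on general planar domains}, Ann. PDE \textbf{7} (2021).

\bibitem{HZ2} Z. Han and A. Zlato\v s, \emph{Uniqueness of positive vorticity solutions to the 2D Euler equations on singular domains}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

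\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{JL} S. Jiao and D. Luo, \emph{On the pathwise uniqueness of stochastic 2D Euler equations with Kraichnan noise and $L^p$-data}, J. Math. Fluid Mech. \textbf{27} (2025).

\bibitem{Kr} R. H. Kraichnan, \emph{Small-scale structure of a scalar field convected by turbulence}, Phys. Fluids \textbf{11} (1968), 945--953.

\bibitem{Ky} N. V. Krylov, \emph{A relatively short proof of It\^o's formula for SPDEs and its applications}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{1} (2013), 152--174.

\bibitem{LMW} C. Lacave, E. Miot and C. Wang, \emph{Uniqueness for the two-dimensional Euler equations on domains with corners}, Indiana Univ. Math. J. \textbf{63} (2014), 1725--1756.

\bibitem{LR} W. Liu and M. R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.

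\bibitem{LSSW} A. Lodhia, S. Sheffield, X. Sun and S. S. Watson, \emph{Fractional Gaussian fields: a survey}, Probab. Surv. \textbf{13} (2016), 1--56.

\bibitem{LT} D. Luo and B. Tang, \emph{Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus}, arXiv:2611.12003.

\bibitem{V} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Y} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}

\end{document}
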